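\documentclass[a4paper,12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\epsilon}{\varepsilon}

\title[Runge's method and small orbits]{Runge's method and the degrees of points in small orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a polynomial of degree $D\ge 2$ over a number field $K$ and let $\alpha\in K$ have infinite orbit. Boxall, Jones and Schmidt bounded the number of irreducible factors of $P^{\circ n}(X)-P^{\circ n}(\alpha)$ over $K$ by $cD^{3n/4+\epsilon n}$. We obtain an effective bound which is polynomial in $n$. Unless $P$ is conjugate to a power map or, up to sign, a Chebyshev polynomial, there are at most $cn^3\log n$ factors and every primitive root has degree at least $c^{-1}D^n/(n^2\log n)$. If in addition $P$ is a composition of unicritical polynomials, for instance if $D=2$, we obtain the optimal bounds $cn$ and $c^{-1}D^n$.
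\end{abstract}

\maketitle

\section{Introduction}
We will show that the number of irreducible factors of $P^{\circ n}(X)-P^{\circ n}(\alpha)$ grows at most polynomially with $n$. Throughout, $P$ is a polynomial of degree $D\ge2$ over a number field $K\subset\C$, its $n$-th iterate is $P^{\circ n}$, and $\alpha\in K$ is not preperiodic. We let $r_{\alpha,n}$ be the number of irreducible factors of $P^{\circ n}(X)-P^{\circ n}(\alpha)$ over $K$, counted with multiplicity. We call $P$ \emph{exceptional} if it is conjugate by a linear polynomial over $\overline\Q$ to $X^D$, $T_D$ or $-T_D$, where $T_D(w+w^{-1})=w^D+w^{-D}$.

\begin{thm}\label{factors}
There is a constant $c>0$, effectively computable from $P$ and $\alpha$, such that the following holds for all $n\ge 2$. If $P$ is not exceptional then
\[
n+1\le r_{\alpha,n}\le c[K:\Q]\,n^3\log n .
\]
If $P$ is exceptional, and $\omega(D)$ is the number of primes dividing $D$, then
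\[
c^{-1}n^{\omega(D)}\le r_{\alpha,n}\le c[K:\Q]\,n^{\omega(D)}.
\]
\end{thm}

To our knowledge the best earlier bound valid for all $P$ and $\alpha$ is $r_{\alpha,n}\le cD^{3n/4+\epsilon n}$, due to Boxall, Jones and Schmidt \cite[Theorem 1.5]{BJS}. They also showed that some element of
\[
S_{\alpha,n}=\{\beta: P^{\circ n}(\beta)=P^{\circ n}(\alpha)\}
\]
has degree at least $cD^{n/4-\epsilon n}$ \cite[Theorem 1.2]{BJS}. Their dependence on $\alpha$ is explicit, which we don't attempt here. When the orbit of $\alpha$ is unbounded at a finite place, they used the $p$-adic B\"ottcher maps of Ingram \cite{Ingram} and DeMarco \textit{et al} \cite{DeMarco} to compare the Galois action on $S_{\alpha,n}$ with that on roots of unity. This was developed further by Schmidt \cite{Schmidt} in his work on the small orbit $\bigcup_nS_{\alpha,n}$. No such comparison is available at an archimedean place, and there the exponents $3/4$ and $1/4$ came from counting algebraic points on a transcendental curve.

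Call $\beta\in S_{\alpha,n}$ \emph{primitive} if it does not lie in $S_{\alpha,m}$ for any $m<n$. The question of bounding the degree of each primitive element from below is raised in the introduction of \cite{BJS}. We deduce the first part of Theorem \ref{factors} from the following answer.

\begin{thm}\label{degrees}
Suppose that $P$ is not exceptional. There is a constant $c>0$, effectively computable from $P$ and $\alpha$, such that
\[
[\Q(\beta):\Q]\ge c\,\frac{D^n}{n^2\log n}
\]
for every $n\ge2$ and every primitive $\beta\in S_{\alpha,n}$.
\end{thm}

Exceptional polynomials have to be excluded, as is shown by $P=X^6$ and $\beta=\zeta\alpha$ with $\zeta$ of order $2^n$. Since $[K(\beta):K]\le D^n$, the bound is optimal up to the factor $n^2\log n$. We expect that this factor can always be removed, so that $r_{\alpha,n}$ has exact order $n$. We are unable to prove this in general, but we do prove it in two cases. The first covers every non-exceptional polynomial which is quadratic or of the form $X^D+a$, with no further condition on $\alpha$. A polynomial is \emph{unicritical} if it has exactly one critical point in $\C$.

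\begin{thm}\label{sharp}
Suppose that $P$ is not exceptional and that either
\begin{enumerate}
\item[(i)] $P$ is a composition of unicritical polynomials over $\overline\Q$, or
\item[(ii)] the orbit of $\alpha$ is unbounded at some finite place of $K$.
\end{enumerate}
Then there is a constant $c>0$, effectively computable from $P$ and $\alpha$, such that for every $n\ge1$ and every primitive $\beta\in S_{\alpha,n}$ we have
\[
[\Q(\beta):\Q]\ge c^{-1}D^n\qquad\text{and}\qquad r_{\alpha,n}\le c[K:\Q]\,n.
\]
\end{thm}

To prove Theorem \ref{degrees} we consider the tower of fields $K(P^{\circ (n-i)}(\beta))$ for $i=0,\ldots,n$. If one step has degree less than $D$ then the same is true at all the conjugates. This gives a point on a cover of the line whose degree is exponential in the number of conjugates taken into account. The conjugates of that point are too few to approach all the points at infinity of the cover, and so Runge's method bounds its height. The bound is violated unless the step is one of the first $O(1)$ or the last $O(\log n)$. The large height of $P^{\circ n}(\alpha)$ is essential here, and we obtain nothing on the eventual stability problem for $P^{\circ n}(X)-\alpha$ studied in \cite{JonesLevy}.

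Irreducibility theorems of Runge type go back to Sprind\v zuk, Bombieri \cite{Bombieri} and D\`ebes \cite{Debes1,Debes2}, and the use of Gel'fond's method to prove them is due to D\`ebes. We need a version in which the height bound does not involve the degree of the cover, and we prove one in Section \ref{runge_section}. The lower bound for that degree is in Section \ref{monodromy_section}. Section \ref{general_section} combines the two to give Theorem \ref{degrees} and the first part of Theorem \ref{factors}, and Section \ref{sharp_section} contains the proof of Theorem \ref{sharp}. The exceptional polynomials are dealt with at the end.

\section{Polynomials for algebraic functions at infinity}\label{runge_section}

Since $[\Q(\beta):\Q]\ge[K(\beta):K]$, it is enough to prove the degree bounds for $[K(\beta):K]$ with one field $K$ chosen in terms of $P$ and $\alpha$. We fix such a field, large enough that after a conjugation we may assume that $P$ is monic. The letter $c$ stands for positive constants which can be computed from $P$ and $\alpha$ and may change from line to line.

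For a place $v$ of $K$ let $\C_v$ be the completion of an algebraic closure of $K_v$, with $|\cdot|_v$ extending the standard absolute value on $\Q$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. We write $h$ for the logarithmic height. The local canonical height
\[
\lambda_v(z)=\lim_{n\to\infty}D^{-n}\log^+|P^{\circ n}(z)|_v
\]
satisfies $\lambda_v(P(z))=D\lambda_v(z)$ and $\bigl|\lambda_v(z)-\log^+|z|_v\bigr|\le\kappa_v$ on $\C_v$, where the $\kappa_v$ are computable and almost all zero. The canonical height $\lambda=\sum_v n_v\lambda_v(\alpha)$ is positive, as $\alpha$ is not preperiodic. For these facts see \cite[Chapter 3]{Silverman}. Each $\lambda_v(\alpha)$ can be computed to any accuracy, so we can find a finite set $V$ of places such that
\begin{equation}\label{choiceofV}
\lambda_v(\alpha)>0\ \text{ for }v\in V\qquad\text{and}\qquad\sum_{v\in V}n_v\lambda_v(\alpha)\ge\tfrac34\lambda .
\end{equation}

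Let $\Psi(w)=w\sum_{n\ge0}\Psi_nw^{-n}$ be the inverse B\"ottcher series. This is the unique such series over $K$ with $\Psi_0=1$ and
\[
P(\Psi(w))=\Psi(w^D).
\]
For $\Psi$ itself the following estimates are well known (compare \cite{Ingram,DeMarco}).

\begin{lemma}\label{series}
Let $\ell$ be a positive divisor of $D$ and let $b\in K$. Let $\psi(w)=w\sum_{n\ge0}\psi_nw^{-n}$ be the series with $\psi_0=1$ and $\psi(w)^\ell+b=\Psi(w^\ell)$. There is an integer $\Delta\ge2$ with $\log\Delta\le c(1+h(b))$ such that, for all $n$, the numbers $\Delta^n\Psi_n$ and $\Delta^n\psi_n$ are algebraic integers and the conjugates of $\Psi_n$ and $\psi_n$ have modulus at most $\Delta^n$.
\end{lemma}

\begin{proof}
Write $P=X^D+a_1X^{D-1}+\cdots+a_D$ and $g(u)=\sum_{n\ge1}\Psi_nu^n$. Then
\[
Dg(u)=g(u^D)-\sum_{i=2}^D\binom Di g(u)^i-\sum_{i=1}^Da_iu^i(1+g(u))^{D-i}.
\]
At a finite place $v$, induction on $n\ge1$ gives $|\Psi_n|_v\le|D|_v\rho_v^n$, where $\rho_v=|D|_v^{-2}\max\{1,|a_1|_v,\ldots,|a_D|_v\}$. At the archimedean places B\"ottcher's theorem \cite[Theorem 9.1]{Milnor} gives $|\Psi_n|_v\le c^n$. This proves the assertions about $\Psi$.

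The denominator and the conjugates of $b$ have modulus at most $e^{ch(b)}$. So the coefficients of $w^{-\ell}(\Psi(w^\ell)-b)$ satisfy bounds of the required form, with an integer $\Delta_1$ say, which we take to be valid for $\Psi$ too. We extract the $\ell$-th root with the binomial series. The numbers $\binom{1/\ell}{i}$ have modulus at most $1$ and denominator dividing $\ell^{2i}$, and $n$ can be written as an ordered sum of positive integers in at most $2^n$ ways. So $\Delta=2\ell^2\Delta_1$ will do.
\end{proof}

In particular $|\psi_n|_v\le\Delta^n$ at every place. For $|w|_v,|w'|_v\ge10\Delta$ it follows that
\[
|\psi(w)-\psi(w')-(w-w')|_v\le|w-w'|_v\sum_{n\ge2}(n-1)10^{-n},
\]
so $\psi$ is injective on this region. We write $\Phi$ for the compositional inverse of $\Psi$. It has coefficients in $K$. At any given place $v$ it converges and is injective for large $|z|_v$, and there $|\Phi(z)-z|_v$ is bounded and $\Phi(P(z))=\Phi(z)^D$.

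We also need a radius of convergence for inverse branches.

\begin{lemma}\label{radius}
Let $R\in\C_v[X]$ have degree $q\ge2$ and let $\gamma\in\C_v$ be at distance $\delta>0$ from the set of critical values of $R$. Put $\theta_v=q^{-2}$ if $v$ lies over a prime $p\le q$ and $\theta_v=1$ otherwise. Then each branch of $R^{-1}$ at $\gamma$ converges on the disk $|t-\gamma|_v<\theta_v\delta$.
\end{lemma}

\begin{proof}
This is clear if $v$ is archimedean, so suppose that it is not. Let $R(a)=\gamma$, write $R(a+u)=\gamma+\sum_{i\ge1} b_iu^i$ and let $\rho$ be the distance from $a$ to the nearest critical point. As $R'(a+u)$ has no zero with $|u|_v<\rho$ we have $|ib_i|_v\rho^{i-1}\le|b_1|_v$. So $|b_i|_v\rho^i\le|b_1|_v\rho/\mu$, where $\mu=\min_{1\le i\le q}|i|_v$. Evaluating at the nearest critical point gives $\delta\le|b_1|_v\rho/\mu$. For $0<|u|_v<\mu\rho$ the term $b_1u$ is strictly larger than the later ones. So the inverse series converges for $|t-\gamma|_v<|b_1|_v\mu\rho$, and this radius is at least $\mu^2\delta\ge\theta_v\delta$.
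\end{proof}

Suppose that $R\in\C[X]$, that $\gamma\in\C$ is not a critical value of $R$ and that $A\subseteq R^{-1}(\gamma)$. The monodromy group of $R$ acts on the subsets of $R^{-1}(\gamma)$, and we let $M(A)$ be the size of the orbit of $A$. For $a\in A$ let $y_a(t)$ be the branch of $R^{-1}$ with $y_a(\gamma)=a$. By Galois theory, $M(A)$ is the degree over $\C(t)$ of the field generated by the elementary symmetric functions of these $y_a$.

\begin{propn}\label{runge}
There is a constant $c_1$, effectively computable from $P$ and $\alpha$, with the following property. Let $j\ge1$, let $\ell$ be a positive divisor of $D$, let $b\in K$ and put
\[
R(X)=P^{\circ j}(X^\ell+b),\qquad q=\ell D^j.
\]
Let $\gamma$ lie in the small orbit of $P^{\circ k}(\alpha)$, where
\begin{equation}\label{heightcondition}
D^k\ge c_1(1+h(b))jq^3 .
\end{equation}
Then $R(X)-\gamma$ has distinct roots, and if $A$ is the set of roots of a factor of this polynomial over $K(\gamma)$ then
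\[
M(A)\le c_1q^2[K(\gamma):K].
\]
\end{propn}

\begin{proof}
Put $\eta=1+h(b)$, $F=K(\gamma)$ and $d=[F:K]$, and take $\psi$ and $\Delta$ from Lemma \ref{series}. We assume that $c_1$ is large. The constants $c$ below do not depend on it. By $\sigma$ we always mean one of the $d$ embeddings of $F$ over $K$ into some $\C_v$. For each of these $\lambda_v(\sigma\gamma)=D^k\lambda_v(\alpha)$.

Suppose first that $v\in V$, and choose $w_\sigma\in\C_v$ with $w_\sigma^q=\Phi(\sigma\gamma)$. Then
\begin{equation}\label{wlarge}
\log|w_\sigma|_v\ge\lambda_v(\alpha)D^k/q-c,
\end{equation}
and by \eqref{heightcondition} we may assume that this exceeds any given constant multiple of $\eta$. Since $R(\psi(w))=\Psi(w^q)$, the numbers $\psi(\zeta w_\sigma)$ with $\zeta^q=1$ are $q$ distinct roots of $R(X)-\sigma\gamma$. This proves the first assertion. Let $B_\sigma$ be the set of those $\zeta$ which give the roots of the image under $\sigma$ of our factor.

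On the disk $|t-\sigma\gamma|_v\le1$ we have
\[
|\Phi(t)/\Phi(\sigma\gamma)-1|_v\le c/|\sigma\gamma|_v\le1/(4q^2).
\]
As $\bigl|\binom{1/q}{i}\bigr|_v\le q^{2i}$, the function $w_\sigma(t)=w_\sigma\cdot(\Phi(t)/\Phi(\sigma\gamma))^{1/q}$ is analytic on this disk, with $|w_\sigma(t)|_v\ge|w_\sigma|_v/2$. It satisfies $\Psi(w_\sigma(t)^q)=t$, so the branches of $R^{-1}$ at $\sigma\gamma$ are the functions $\psi(\zeta w_\sigma(t))$.

Now write $M=M(A)$ and suppose, for a contradiction, that
\begin{equation}\label{Mlarge}
M\ge6(\#V)[K:\Q]q^2d .
\end{equation}
Choose symmetric polynomials $\phi_1,\ldots,\phi_M$ over $\Z$ in $\#A$ variables whose values at $(y_a(t))_{a\in A}$ are linearly independent over $\C(t)$. Let $L$ be an integer which is sufficiently large in terms of all the data so far. In particular each $\phi_i$ has degree at most $L$ and the moduli of its coefficients add up to at most $2^L$. For rational integers $p_{i,s}$, not all zero, put
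\[
\mathcal A(t,Y)=\sum_{i=1}^M\sum_{s=0}^{L-1}p_{i,s}t^s\phi_i(Y),\qquad f(t)=\mathcal A\bigl(t,(y_a(t))_{a\in A}\bigr).
\]
Then $f$ is nonzero. It lies in $F[[t-\gamma]]$, because $A$ is stable under conjugation over $F$. For $v\in V$ and each $\sigma$ put
\[
g_\sigma(w)=\mathcal A\bigl(\Psi(w^q),(\psi(\zeta w))_{\zeta\in B_\sigma}\bigr)=\sum_{n\ge-2qL}g_{\sigma,n}w^{-n}.
\]
The coefficients lie in the extension of $K$ by the $q$-th roots of unity, which has degree at most $q[K:\Q]$ over $\Q$. For $|t-\sigma\gamma|_v\le1$ we have
\begin{equation}\label{link}
(\sigma f)(t)=g_\sigma(w_\sigma(t)).
\end{equation}

Each $g_{\sigma,n}$ is a linear form in the $p_{i,s}$. After the substitution, $t^s\phi_i(Y)$ becomes a sum of at most $2^L$ terms. Up to sign each term is a product of at most $2L$ of the series $\Psi(w^q)$ and $\psi(\zeta w)$, and has a pole of order at most $2qL$. By Lemma \ref{series} the linear form $\Delta^{n+2qL}g_{\sigma,n}$ therefore has algebraic integer coefficients, whose conjugates have modulus at most
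\[
2^L\cdot2^{n+2qL+2L}\Delta^{2(n+2qL)}\le\Delta^{3n+9qL}.
\]
We require that $g_{\sigma,n}=0$ for all $n<qL$, all $v\in V$ and all $\sigma$. Written in terms of integral bases, these conditions are at most $3(\#V)[K:\Q]q^2dL$ linear equations over $\Z$. Their coefficients are bounded by $\Delta^{12qL}$ times a number independent of $L$. By \eqref{Mlarge} there are at least twice as many unknowns. So for large $L$, Siegel's lemma \cite[Lemma 2.9.1]{BG} gives a nonzero solution with
\[
\sum|p_{i,s}|\le\Delta^{13qL}.
\]
Fix this solution and put $\Theta=\Delta^{25}$, so that $\log\Theta\le c\eta$. For $n\ge qL$ the number $\Delta^{3n}g_{\sigma,n}$ is an algebraic integer and the conjugates of $g_{\sigma,n}$ have modulus at most $\Theta^n$. With Liouville's inequality this gives
\begin{equation}\label{coefficients}
|g_{\sigma,n}|_v\le\Theta^n,\qquad\text{and}\qquad\log|g_{\sigma,n}|_v\ge-cq\eta n\quad\text{if }g_{\sigma,n}\ne0.
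\end{equation}
Let $T$ be the order of vanishing of $f$ at $\gamma$. Let $J$ be the least $n$ such that $g_{\sigma,n}\neq0$ for some $v\in V$ and some $\sigma$. This exists by \eqref{link}, and $J\ge qL$. We will compare $T$ and $J$ in two ways.

First take $\sigma$ with $g_{\sigma,J}\ne0$. The function $u^{-J}g_\sigma(1/u)$ is analytic for $|u|_v\le1/(2\Theta)$ and is bounded there by $2\Theta^J$. By \eqref{link} it vanishes to order $T$ at $1/w_\sigma$. Jensen's inequality, which is valid over $\C_v$ for every $v$, gives
\[
|g_{\sigma,J}|_v\le2\Theta^J\bigl(2\Theta/|w_\sigma|_v\bigr)^T .
\]
With \eqref{wlarge} and \eqref{coefficients} we get
\begin{equation}\label{first}
TD^k\le cq^2\eta J.
\end{equation}

For the second comparison we apply the product formula to the coefficient $\xi\in F^*$ of $(t-\gamma)^T$ in $f$. If $v\in V$ then \eqref{link}, \eqref{coefficients} and Cauchy's inequality give $|\sigma\xi|_v\le2(2\Theta/|w_\sigma|_v)^J$ for every $\sigma$. So
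\begin{equation}\label{inV}
\log|\sigma\xi|_v\le-\lambda_v(\alpha)D^kJ/q+c\eta J .
\end{equation}
If $v\notin V$ let $\delta_\sigma$ be the distance from $\sigma\gamma$ to the critical values of $R$ in $\C_v$, and put $\rho_\sigma=\theta_v\min\{1,\delta_\sigma\}$. By Lemma \ref{radius} the branches of $R^{-1}$ converge for $|t-\sigma\gamma|_v<\rho_\sigma$. Their values are roots of the monic polynomial $R(X)-t$. So on this disk the $\phi_i$, evaluated at these branches, are bounded by some $C_v\ge1$ which is independent of $L$ and equals $1$ for almost all $v$. Cauchy's inequality now gives
\begin{equation}\label{notinV}
\log|\sigma\xi|_v\le L(D^k\lambda_v(\alpha)+\kappa_v)+T\log\frac1{\rho_\sigma}+\log C_v+c\,\epsilon_v\eta qL,
\end{equation}
where $\epsilon_v$ is $1$ for archimedean $v$ and $0$ otherwise.

The critical values of $R$ are among $P^{\circ j}(b)$ and the first $j$ iterates of the critical points of $P$. There are at most $Dj$ of them, and each has height at most $cq\eta$. Also $h(\gamma)\le cD^k$. So, with $z$ running over the critical values,
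\[
\sum_{v\notin V}\frac{n_v}d\sum_\sigma\log\frac1{\rho_\sigma}\le2q\log q+\sum_zh(\gamma-z)\le cjD^k .
\]
We may assume that $\sum_{v\notin V}n_v\log C_v\le L$. We add up \eqref{inV} and \eqref{notinV} with weights $n_v/d$. Using \eqref{choiceofV} and $L\le J/q$ we find that
\[
0\le-\tfrac34\lambda D^kJ/q+\tfrac14\lambda D^kJ/q+c\eta J+cjTD^k .
\]
By \eqref{first} it follows that $D^k\le c\eta jq^3$. This contradicts \eqref{heightcondition} once $c_1$ is large enough.
\end{proof}

\section{Monodromy over $\C$}\label{monodromy_section}

In this section $P$ is monic and not exceptional, and we give lower bounds for $M(A)$. For quadratic and unicritical polynomials the relevant groups have been described in detail by Pink \cite{Pink} and by Adams and Hyde \cite{AdamsHyde}. We need much less information, but we need it for every $P$.

For $m\ge0$ and $x\in\Z/D^m\Z$ let
\[
y_{m,x}(s)=\Psi\left(\exp\frac{s+2\pi ix}{D^m}\right),
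\]
which is analytic when $\Re s$ is large. Put $t=y_{0,0}$. Then $P(y_{m+1,x})=y_{m,x}$, and the $y_{m,x}$ are the roots of $P^{\circ m}(X)-t$. Let $E$ be the field generated over $\C$ by all of them and let $G=\operatorname{Gal}(E/\C(t))$. Through the labels $x$, the group $G$ acts faithfully on $\Z_D=\varprojlim\Z/D^m\Z$. The substitution $s\mapsto s+2\pi i$ gives an element $\tau\in G$ with $\tau(x)=x+1$. Let $G_j$ be the normal subgroup of elements acting trivially modulo $D^j$.

For $g\in G$ and $0\le x<D^j$ the \emph{section} $g|_{j,x}$ is defined by
\[
g(x+D^jz)=x'+D^j\,g|_{j,x}(z)\qquad(z\in\Z_D),
\]
where $0\le x'<D^j$. The substitution $s\mapsto(s+2\pi ix)/D^j$ sends $y_{m,z}$ to $y_{j+m,x+D^jz}$. So it identifies $E$ with the field generated by the iterated preimages of $y_{j,x}$, and sections are again elements of $G$. The element $\tau^{D^j}$ lies in $G_j$, and $\tau^{D^j}|_{j,x}=\tau$ for all $x$. Conjugating an element of $G_j$ by $\tau$ permutes its $D^j$ sections cyclically, up to conjugation by powers of $\tau$.

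\begin{lemma}\label{gap}
There are $\delta_1\in(0,1]$ and $k_1\ge1$, effectively computable from $P$, such that for each $j\ge0$ some $f\in G_j$ satisfies
\[
f|_{j,0}\notin G_{k_1}\qquad\text{and}\qquad f|_{j,x}=1\quad\text{for }0<x<\delta_1D^j .
\]
\end{lemma}

\begin{proof}
Suppose first that $P$ has a critical point $z$ with infinite orbit. Here we use the familiar argument with inertia groups. Choose $k_1$ so that $z_1=P^{\circ k_1}(z)$ lies in the strict forward orbit of every critical point whose orbit meets that of $z$. Let $f$ be a topological generator of an inertia group of $G$ over $z_2=P^{\circ j}(z_1)$. The cycles of $f$ modulo $D^m$ correspond, compatibly as $m$ varies, to the solutions of $P^{\circ m}(X)=z_2$, and their lengths are the multiplicities. Suppose that $z'$ is critical and $P^{\circ m}(z')=z_2$. Then $P^{\circ i}(z')=z_1$ for some $i\ge1$, and $m=i+j$ because $z'$ is not preperiodic. So $f\in G_j$, and the only section $f|_{j,x}$ which can be nontrivial is the one corresponding to $z_1$. That section is not in $G_{k_1}$, since $z$ is critical. After conjugating by a power of $\tau$ we are done, with $\delta_1=1$.

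Now suppose that the union $Z$ of the forward orbits of the critical values is finite. We use the following standard facts \cite[\S\S9, 17--19]{Milnor}. The filled Julia set $\mathcal K$ is connected and locally connected. The map $\Psi$ takes $|w|>1$ conformally onto $\C\setminus\mathcal K$ and extends continuously to the unit circle, which it maps onto the Julia set $\mathcal J$. And $P$ expands an orbifold metric, so that the lifts by $P^{\circ j}$ of a fixed piecewise smooth path in $\C\setminus Z$ have diameters tending uniformly to zero.

The group $\pi_1(\C\setminus Z,t(1))$ acts by analytic continuation, and its image $\Gamma$ in $G$ is dense. If $g\in\Gamma$ is given by a loop, then $g|_{j,x}$ is given by a loop made of three pieces. The first runs from $t(1)$ to $y_{j,x}(1)$ and is the image under $\Psi\circ\exp$ of the segment from $1$ to $(1+2\pi ix)/D^j$. The second is the lift of the original loop by $P^{\circ j}$, from $y_{j,x}(1)$ to $y_{j,x'}(1)$. The third returns to $t(1)$ along the image of the corresponding segment for $x'$. The first and third pieces avoid $\mathcal K$. This is a standard action of the iterated monodromy group $\Gamma$ in the sense of Nekrashevych, and by \cite[Section 6.4]{Nekrashevych} it is contracting. In particular each $g\in\Gamma$ has only finitely many sections. (The reason is that the loops just described have bounded orbifold length up to homotopy, and so fall into finitely many classes in the orbifold fundamental group.) We can therefore fix a finite set $\mathcal N$ of generators of $\Gamma$ which is closed under taking sections.

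We claim that there are $j_0$ and $x_0$ such that
\begin{equation}\label{synchronise}
g|_{j_0,x_0}\ \text{ is a power of $\tau$ for every }g\in\mathcal N .
\end{equation}
As $\mathcal K$ is arcwise connected, there is a finite topological tree $\mathcal T$ with $Z\subseteq\mathcal T\subseteq\mathcal K$. Suppose that $\mathcal J\subseteq\mathcal T$. Then $\mathcal K=\mathcal J=\mathcal T$, since $\C\setminus\mathcal T$ is connected. So $\mathcal T$ is completely invariant, and the valence of a point $z\in\mathcal T$ is the valence of $P(z)$ times the local degree of $P$ at $z$. The points of valence at least $3$ form a finite backward invariant subset of $\mathcal J$, which must be empty. So $\mathcal T$ is an arc, and after a conjugation its ends are $\pm2$. By the formula for valences, $\pm2$ are simple roots of $P^2-4$ and the other roots are double. Hence $(X^2-4)P'(X)^2=D^2(P(X)^2-4)$. This gives $P=\pm T_D$, which we have excluded.

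So there is a disk which is disjoint from $\mathcal T$ and centred at a point $\Psi(e^{2\pi i\theta})$ with $0\le\theta<1$. Fix loops representing the elements of $\mathcal N$. If $j_0$ is large and $x_0=\lfloor\theta D^{j_0}\rfloor$ then their lifts starting at $y_{j_0,x_0}(1)$ stay in this disk. Each $g|_{j_0,x_0}$ is then given by a loop in $\C\setminus\mathcal T$. The fundamental group of $\C\setminus\mathcal T$ is generated by a loop around infinity, and \eqref{synchronise} follows.

Next, $\tau^{D^j}$ is never central in $G$. For if it were then, for each $m>j$, the function $y_{m,D^j}$ would be fixed by the stabilizer of $y_{m,0}$. Being integral over $\C[t]$, it would be a polynomial in $y_{m,0}$, and comparing growth shows that this polynomial would be linear. So $\Psi(\zeta w)-\zeta\Psi(w)$ would be constant for roots of unity $\zeta$ of arbitrarily large order. This forces $\Psi$ to be linear and $P$ to be conjugate to $X^D$.

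Given $j$, we can thus choose $g\in\mathcal N$ such that $f=g^{-1}\tau^{-D^j}g\tau^{D^j}$ is nontrivial. We have $f\in G_j$ and
\[
f|_{j,x}=(g|_{j,x})^{-1}\tau^{-1}(g|_{j,x})\tau .
\]
These sections lie in a finite set independent of $j$, so there is a $k_1$ such that none of the nontrivial ones lies in $G_{k_1}$. If $j\ge j_0$ and $x=x_1+D^{j-j_0}x_0$ with $0\le x_1<D^{j-j_0}$ then
\[
g|_{j,x}=(g|_{j-j_0,x_1})|_{j_0,x_0}
\]
is a power of $\tau$, and so $f|_{j,x}=1$. Hence $f$ has $D^{j-j_0}$ consecutive trivial sections. We conjugate by a power of $\tau$ so that the last nontrivial section before this run, in the cyclic order, moves to $x=0$. This proves the lemma with $\delta_1=D^{-j_0}$, the second condition being empty if $j<j_0$.

Finally, the sections of a loop can be computed, and the identities we need for $\mathcal N$ and for \eqref{synchronise} already hold in the orbifold fundamental group, which is a free product of cyclic groups. So $\mathcal N$, $j_0$ and $x_0$ can be found by a search. The commutators above are then given by explicit finite automata, from which $k_1$ can be read off.
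\end{proof}

The fact that a finite tree takes up only a small part of the Julia set, outside the Chebyshev case, is also exploited by Habegger and Schmidt \cite{HabeggerSchmidt}, for a different purpose.

When $P$ is decomposable, the element given by Lemma \ref{gap} might only see one of its composition factors. To get around this we use the following result. A version of it was also proved by Pakovich \cite{Pakovich}.

\begin{thm}[{Zieve and M\"uller \cite[Theorem 1.4]{ZieveMueller}}]\label{ZM}
Suppose that $P$ is not exceptional and that $U\circ W=P^{\circ k}$ with $U,W\in\C[X]$ and $k\ge1$. Then
\[
U=P^{\circ a}\circ\hat U,\qquad W=\hat W\circ P^{\circ a'},\qquad\hat U\circ\hat W=P^{\circ k'}
\]
for some $\hat U,\hat W\in\C[X]$ and $a,a',k'\ge0$ with $k'\le\log_2(D+2)$.
\end{thm}

Call a polynomial $Q$ of degree at least $2$ \emph{admissible} if its degree divides $D$ and $Q(X)-t$ splits over $E$. For instance $P$ is admissible. We say that a set $A$ \emph{cuts} a fibre of $Q$ if it contains some but not all of the points of that fibre.

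\begin{propn}\label{orbit}
There are $\delta>0$ and $k_0\ge1$, effectively computable from $P$, with the following property. Let $Q$ be admissible, let $m\ge k_0$ and suppose that $\gamma$ is not a critical value of $R=P^{\circ m}\circ Q$. Suppose that $A\subseteq R^{-1}(\gamma)$ cuts $\nu$ fibres of $Q$. Then $A$ has at least $2^{\delta\nu}$ images under those elements of the monodromy group of $R$ which fix every root of $P^{\circ(m-k_0)}(X)-\gamma$. In particular $M(A)\ge2^{\delta\nu}$.
\end{propn}

\begin{proof}
Put $k_0=k_1+\lceil\log_2(D+2)\rceil$ and $j=m-k_0$. By analytic continuation we identify $R^{-1}(\gamma)$ with the set of roots of $R(X)-t$. For $x\in\Z/D^j\Z$ let $Y_x$ be the set of roots of $P^{\circ k_0}(Q(X))=y_{j,x}$. As $Q$ is admissible, $Y_x$ lies in the field generated by the iterated preimages of $y_{j,x}$. The group $G_j$ preserves each $Y_x$, and we have to count the images of $A$ under $G_j$. Let
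\[
N=\{f\in G_j: f|_{j,x}=1\text{ for }0<x<\delta_1D^j\}.
\]
This is a normal subgroup of $G_j$ which fixes $Y_x$ pointwise for $0<x<\delta_1D^j$.

We first show that the orbits of $N$ on $Y_0$ are unions of fibres of $Q$. As $s$ moves to $s+2\pi iD^j$ the point $y_{j,0}(s)$ goes once around infinity. So $\tau^{D^j}\in G_j$ acts as a single cycle on $Y_0$, and also on $Y_0'=Q(Y_0)$. A partition invariant under such a cycle is the partition into orbits of a subgroup of the cyclic group which it generates. In particular its parts have a common size, and this size determines it.

The partition of $Y_0'$ into $N$-orbits is invariant under $G_j$. Since $G_j$ is normal in $G$, the image of this partition under any element fixing $y_{j,0}$ is also invariant under $G_j$, and so is the same partition. The $N$-orbits thus form a system of blocks for the Galois group of $P^{\circ k_0}(X)-y_{j,0}$ over $\C(y_{j,0})$. By L\"uroth's theorem there is a decomposition $P^{\circ k_0}=U\circ W$ into polynomials such that these orbits are the fibres of $W$. Apply Theorem \ref{ZM}. For $y\in Y_0'$ the group $N$ fixes $W(y)$, and therefore it fixes $\hat U(W(y))=P^{\circ(k_0-a)}(y)$. So $f|_{j,0}\in G_a$ for all $f\in N$, and Lemma \ref{gap} gives $a<k_1$. Hence $a'=k_0-k'-a\ge1$, and the size $\deg W$ of the $N$-orbits on $Y_0'$ is divisible by $D$. The $N$-orbits on $Y_0$ map onto these, so their size is divisible by $D$ and hence by $\deg Q$. Both these orbits and the fibres of $Q$ are orbits of subgroups of one cyclic group acting simply transitively on $Y_0$. So the former are unions of the latter, as claimed.

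There are at least $\nu D^{-k_0}$ residues $x$ such that $A$ cuts a fibre of $Q$ inside $Y_x$. By averaging, some run of $\lceil\delta_1D^j\rceil$ consecutive residues contains $u\ge\delta_1\nu D^{-k_0}$ of them. Represent these by integers $x_1<\cdots<x_u$ with $x_u-x_1<\delta_1D^j$. By what we have just shown, there is $f_i\in\tau^{x_i}N\tau^{-x_i}$ which does not preserve $A\cap Y_{x_i}$. This $f_i$ fixes $Y_{x_{i+1}},\ldots,Y_{x_u}$ pointwise. Then the $2^u$ sets
\[
f_u^{e_u}\cdots f_1^{e_1}(A)\qquad(e_1,\ldots,e_u\in\{0,1\})
\]
are distinct. For suppose that two coincide, and let $i$ be the largest index at which the exponents differ. Cancelling the factors with larger index and intersecting with $Y_{x_i}$ shows that $f_i$ preserves $A\cap Y_{x_i}$, which is false. So we can take $\delta=\delta_1D^{-k_0}$.
\end{proof}

\begin{cor}\label{levels}
Suppose that $\gamma$ is not a critical value of $P^{\circ j}$ and that $A$ is a set of roots of $P^{\circ j}(X)-\gamma$. For $1\le l\le j$ let $\nu_l$ be the number of fibres of $P$ cut by $P^{\circ(j-l)}(A)$. Then
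\[
\log_2M(A)\ge\frac{\delta}{k_0+1}\sum_{k_0<l\le j}\nu_l .
\]
\end{cor}

\begin{proof}
Put $A_l=P^{\circ(j-l)}(A)$ for $0\le l\le j$, regarded as a set of roots of $P^{\circ l}(X)-\gamma$. For $l'\le l$ the orbit of $A_l$ maps equivariantly onto the orbit of $A_{l'}$, with fibres of equal size. So $M(A_l)$ is nondecreasing in $l$. For $l>k_0$, Proposition \ref{orbit} with $Q=P$ and $m=l-1$ gives
\[
M(A_l)\ge2^{\delta\nu_l}M(A_{l-k_0-1}).
\]
We multiply these inequalities along the residue class modulo $k_0+1$ which contributes most to the sum.
\end{proof}

\section{General Galois bounds}\label{general_section}

To start the argument we need to know that the degrees of primitive elements tend to infinity, uniformly along the orbit of $\alpha$. Any rate will do, and a local argument is enough.

\begin{lemma}\label{local}
For each $m\ge1$ there is an $i_0$, effectively computable from $P,\alpha$ and $m$, such that $[K(\gamma):K]>m$ whenever $k\ge0$, $i\ge i_0$ and $\gamma$ is a primitive element of $S_{P^{\circ k}(\alpha),i}$.
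\end{lemma}

\begin{proof}
Fix a place $v$ over a prime $p>D$ at which $\alpha$ and the coefficients of $P$ are integral. Suppose that $\gamma$ lies in the small orbit of $P^{\circ k}(\alpha)$ and that $[K(\gamma):K]\le m$. Then $x=\gamma$ and $y=P^{\circ k}(\alpha)$ can be viewed as integers of an extension of $K_v$ of degree at most $m$, with maximal ideal $\mathfrak m$ say. The residue field has at most $N$ elements and $|z|_v\le\theta<1$ on $\mathfrak m$, where $N$ and $\theta$ depend only on $v$ and $m$. We know that $x$ and $y$ become equal after some number of iterations of $P$, and we have to bound this number. In doing so we may replace $x$ and $y$ by their images under a bounded iterate.

After $N$ iterations their reductions are periodic. The reductions are then equal, as $P$ is injective on the periodic points of the residue field. So $x$ and $y$ lie in one residue class, which is mapped to itself by an iterate $f=P^{\circ l}$ with $1\le l\le N$. If $f'(x)$ is a unit then $f$ is injective on this class, and $x=y$.

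Otherwise $f$ contracts the class by a factor $\theta$, and so has a fixed point $z_0$ in it. Write
\[
\phi(u)=f(z_0+u)-z_0=au^e+\cdots
\]
with $a\ne0$, the omitted terms having higher degree and integral coefficients. The exponent $e$ is a product of local degrees of $P$, so it is prime to $p$. As $z_0$ is one of the finitely many points of period at most $N$, we have an effective lower bound for $|a|_v$. So after boundedly many iterations $u=x-z_0$ and $u'=y-z_0$ have absolute value less than $|a|_v$. For such arguments $\phi(u)\in au^e(1+\mathfrak m)$. In particular if one of $u,u'$ is zero then so is the other, and we are done.

If neither is zero then $\phi^{\circ n}(u)/\phi^{\circ n}(u')\in(u/u')^{e^n}(1+\mathfrak m)$ for all $n$. So $u/u'$ is a unit whose reduction has order dividing a power of $e$, and hence dividing $e^N$. After $N$ more iterations of $f$ we have $u/u'\in1+\mathfrak m$. This condition is preserved by $\phi$, and as $e$ is a unit it implies that
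\[
|\phi(u)-\phi(u')|_v=|a|_v|u|_v^{e-1}|u-u'|_v.
\]
So $u=u'$, since otherwise their iterates would never become equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degrees}]
We may assume that $n$ is larger than an effectively computable constant. Let $\beta\in S_{\alpha,n}$ be primitive, and for $0\le i\le n$ put
\[
\gamma_i=P^{\circ(n-i)}(\beta),\qquad d_i=[K(\gamma_i):K].
\]
So $\gamma_i$ is a primitive element of $S_{P^{\circ(n-i)}(\alpha),i}$. We have $d_0=1$ and $d_{i-1}\le d_i\le Dd_{i-1}$. Call $i\ge1$ \emph{deficient} if $d_i<Dd_{i-1}$.

Let $0\le a<i\le n$, put $j=i-a$ and suppose that
\begin{equation}\label{window}
D^{n-i}\ge c_1jD^{2j}.
\end{equation}
Then Proposition \ref{runge} applies with $\ell=1$, $b=0$, $\gamma=\gamma_a$ and $k=n-a$. For the set $A$ of conjugates of $\gamma_i$ over $K(\gamma_a)$ it gives
\[
M(A)\le c_1D^{2j}d_a\le c_1D^{2i}.
\]
For $a<l\le i$ the set $P^{\circ(i-l)}(A)$ consists of the conjugates of $\gamma_l$ over $K(\gamma_a)$. It contains $d_l/d_{l-1}$ of the $D$ preimages of each conjugate of $\gamma_{l-1}$. So if $l$ is deficient, it cuts $d_{l-1}/d_a$ fibres of $P$. By Corollary \ref{levels} there is an effectively computable $c_2\ge1$ such that \eqref{window} implies
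\begin{equation}\label{key}
\sum_{\substack{a+k_0<l\le i\\ l\text{ deficient}}}d_{l-1}\le c_2\,i\,d_a .
\end{equation}

We first use this with $a=0$ and $i\le n/4$, where \eqref{window} holds because $n$ is large. By Lemma \ref{local} there is a constant $i_0\ge k_0$ such that $d_l\ge2c_2$ for $l\ge i_0$. Then \eqref{key} shows that at most $i/2$ of the $l$ with $i_0<l\le i$ are deficient. Hence $d_i\ge D^{i/2-i_0}$ for all $i\le n/4$. If now $i$ is deficient and $i_0<i\le n/4$, then \eqref{key} gives
\[
D^{(i-1)/2-i_0}\le d_{i-1}\le c_2i ,
\]
and so $i$ is bounded. We have thus found a constant $i_1$ such that there is no deficient $i$ with $i_1<i\le n/4$.

If there is no deficient $i>i_1$ at all then $d_n\ge D^{n-i_1}$ and we are done. Otherwise let $i$ be the least one. Then $i>n/4$ and
\begin{equation}\label{lower}
d_n\ge d_{i-1}\ge D^{i-1-i_1}.
\end{equation}
Let $j$ be the least integer with $j>k_0$ and $D^{j-1}>c_2n$, and put $a=i-j$. As $n$ is large we have $a\ge i_1$, and so
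\[
d_{i-1}=D^{j-1}d_a>c_2\,i\,d_a.
\]
Thus \eqref{key} fails, and so \eqref{window} must fail too. That is,
\[
D^{n-i}<c_1jD^{2j}\le cn^2\log n .
\]
Together with \eqref{lower} this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factors} for non-exceptional $P$]
Here $K$ is the arbitrary field of the statement. The polynomial $P^{\circ n}(X)-P^{\circ n}(\alpha)$ is the product of $X-\alpha$ and the $n$ nonconstant polynomials
\[
\frac{P^{\circ m}(X)-P^{\circ m}(\alpha)}{P^{\circ(m-1)}(X)-P^{\circ(m-1)}(\alpha)}\qquad(1\le m\le n),
\]
and this gives the lower bound.

The multiplicity of a root $\beta$ is the product of the local degrees of $P$ at $\beta,\ldots,P^{\circ(n-1)}(\beta)$. These points are distinct, as $\beta$ is not preperiodic, so the multiplicity is at most $2^{D-1}$. The roots of any irreducible factor are primitive elements of a single $S_{\alpha,m}$ with $m\le n$. For $m\ge2$, Theorem \ref{degrees} shows that such a factor has degree at least
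\[
\frac{cD^m}{[K:\Q]m^2\log m}.
\]
As $\#S_{\alpha,m}\le D^m$, there are at most $c[K:\Q]m^2\log m$ distinct factors of this kind. There are at most $D$ with $m\le1$, and summing over $m$ gives the upper bound.
\end{proof}

\section{Optimal bounds}\label{sharp_section}

We now prove Theorem \ref{sharp}. The bound for $r_{\alpha,n}$ follows from the bound for the degrees by the argument just given. So, in the notation of the proof of Theorem \ref{degrees}, we have to show that $d_n\ge cD^n$ for large $n$. Recall that no index in $(i_1,n/4]$ is deficient.

In case (i) we take a norm, which moves the information from a deficient step to a field of bounded degree. Taking norms is a standard device for unicritical polynomials, see for instance \cite[Section 2]{HJM}.

\begin{proof}[Proof in case (i)]
After rescaling the composition factors and splitting them further, we can write $P=U_1\circ\cdots\circ U_s$ with
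\[
U_r=(X-a_r)^{\ell_r}+b_r
\]
and each $\ell_r$ prime. We take our field $K$ to contain all the $a_r$ and $b_r$, and also $\sqrt{-1}$, so that $-1$ is an $\ell$-th power in $K$ for every prime $\ell$. As before we may assume that there is a least deficient $i>i_1$. By \eqref{lower} it is enough to show that $D^n\le cD^i$.

Put $z_s=\gamma_i$ and $z_{r-1}=U_r(z_r)$, so that $z_0=\gamma_{i-1}$. Let $r$ be least such that $[K(z_r):K(z_{r-1})]<\ell_r$, and put $\ell=\ell_r$. Then $X^\ell-(z_{r-1}-b_r)$ is reducible over $K(z_{r-1})$. As $\ell$ is prime, $z_{r-1}-b_r$ is an $\ell$-th power in this field.

Fix a constant $j\ge k_0$ such that
\begin{equation}\label{choiceofj}
2^{\delta D^j}>c_1D^{2j+2+i_1},
\end{equation}
and put $a=i_1+j$. Since $i>n/4$ we may assume that $a<i$. Let
\[
W=P^{\circ(i-1-a)}\circ U_1\circ\cdots\circ U_{r-1},\qquad b=W(b_r).
\]
Comparing with the canonical height gives $h(b)\le cD^i$. By the choices of $i$ and $r$, the minimal polynomial of $z_{r-1}$ over $K(\gamma_a)$ is $W(X)-\gamma_a$. So the norm of $z_{r-1}-b_r$ to $K(\gamma_a)$ is $\pm(\gamma_a-b)$. Hence there is $y\in K(\gamma_a)$ with $Q(y)=\gamma_a$, where $Q=X^\ell+b$.

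This $Q$ is admissible. For $W\circ U_r$ is a left composition factor of an iterate of $P$, and so $W(U_r(X))-t$ splits over $E$. Thus $z-b_r$ is an $\ell$-th power in $E$ for each root $z$ of $W(X)-t$, and the product of these differences is $\pm(t-b)$.

Let $R=P^{\circ j}\circ Q$, of degree $q\le D^{j+1}$, and let $A$ be the set of conjugates of $y$ over $K(\gamma_{i_1})$. Suppose that
\[
D^{n-i_1}\ge c_1(1+h(b))jq^3.
\]
By Proposition \ref{runge} the polynomial $R(X)-\gamma_{i_1}$ then has distinct roots, and $M(A)\le c_1D^{2j+2+i_1}$. On the other hand $K(y)=K(\gamma_a)$ has degree $D^j$ over $K(\gamma_{i_1})$. So $A$ has exactly one point in each of $D^j$ fibres of $Q$, and Proposition \ref{orbit} gives $M(A)\ge2^{\delta D^j}$. This contradicts \eqref{choiceofj}. We conclude that $D^n\le c(1+h(b))\le cD^i$, as required.
\end{proof}

In case (ii) we follow the $p$-adic argument of \cite[Section 6]{BJS}. The new point is that, because one step of the tower is known to have full degree, every primitive $\beta$ has a conjugate to which that argument applies with full strength.

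\begin{proof}[Proof in case (ii)]
Let $v$ be a place over a prime $p$ with $\lambda_v(\alpha)>0$. Fix $k$ such that $\Phi$ is defined, nonzero and injective on the set of $z\in\C_v$ with $\lambda_v(z)\ge D^k\lambda_v(\alpha)$. For an embedding $\sigma$ of $\overline\Q$ into $\C_v$ over $K$, and for $i\le n-k$, put
\[
\zeta_i=\frac{\Phi(\sigma\gamma_i)}{\Phi(P^{\circ(n-i)}(\alpha))}.
\]
Then $\zeta_0=1$ and $\zeta_i^D=\zeta_{i-1}$. As $\Phi$ has coefficients in $K$, each $\zeta_i$ lies in the complete field $K_v(\sigma\beta)$.

The index $i_1+1$ is not deficient. So if we vary $\sigma$, keeping $\sigma\gamma_{i_1}$ fixed, then $\zeta_{i_1+1}$ runs over all the $D$-th roots of $\zeta_{i_1}$. We can therefore choose $\sigma$ so that the order of $\zeta_{i_1+1}$ is divisible by every prime factor of $D$. Then the order of $\zeta_{n-k}$ is divisible by $D^{m}$, where $m=n-k-i_1-1$. A root of unity of order $D^m$ has degree at least $cD^m$ over $\Q_p$, with $c$ computable from $p$ and $D$ (see \cite[Corollary 6.7]{BJS}). Hence
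\[
d_n\ge[K_v(\sigma\beta):K_v]\ge cD^n. \qedhere
\]
\end{proof}

\section{The exceptional examples}

It remains to prove Theorem \ref{factors} for exceptional $P$. Passing to an extension of $K$ of degree $e$ multiplies $r_{\alpha,n}$ by a number between $1$ and $e$. So we may assume that $P$ is $X^D$ or $\pm T_D$, and in the second case that $\alpha=w+w^{-1}$ with $w\in K$. Then $P^{\circ n}$ is $X^{D^n}$ or $\pm T_{D^n}$, and the roots of $P^{\circ n}(X)-P^{\circ n}(\alpha)$ are respectively the numbers
\[
\zeta\alpha\qquad\text{or}\qquad\zeta w+(\zeta w)^{-1},\qquad\text{where }\zeta^{D^n}=1 .
\]
As $\alpha$ is not preperiodic, $\alpha\neq0$ in the first case and $w$ is not a root of unity in the second. So these roots are distinct, and $r_{\alpha,n}$ is the number of Galois orbits over $K$ of $D^n$-th roots of unity. The roots of unity of any one order form at least one and at most $[K:\Q]$ orbits. If $D=\prod p^{e_p}$ then the number of possible orders is $\prod(1+ne_p)$, which lies between $n^{\omega(D)}$ and $Dn^{\omega(D)}$. This completes the proof.

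\begin{thebibliography}{99}

\bibitem{AdamsHyde} O. Adams and T. Hyde, \emph{Profinite iterated monodromy groups of unicritical polynomials}, arXiv:2504.13028.

\bibitem{Bombieri} E. Bombieri, \emph{On Weil's ``th\'eor\`eme de d\'ecomposition''}, Amer. J. Math. \textbf{105} (1983), 295--308.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BJS} G. Boxall, G. Jones and H. Schmidt, \emph{Rational values of transcendental functions and arithmetic dynamics}, J. Eur. Math. Soc. \textbf{24} (2022), 1567--1592. Numbering as in arXiv:1808.07676.

\bibitem{Debes1} P. D\`ebes, \emph{$G$-fonctions et th\'eor\`eme d'irr\'eductibilit\'e de Hilbert}, Acta Arith. \textbf{47} (1986), 371--402.

\bibitem{Debes2} P. D\`ebes, \emph{Hilbert subsets and $s$-integral points}, Manuscripta Math. \textbf{89} (1996), 107--137.

\bibitem{DeMarco} L. DeMarco, D. Ghioca, H. Krieger, K. D. Nguyen, T. J. Tucker and H. Ye, \emph{Bounded height in families of dynamical systems}, Int. Math. Res. Not. (2019), no. 8, 2453--2482.

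\bibitem{HabeggerSchmidt} P. Habegger and H. Schmidt, \emph{Dynamical canonical heights and finite trees}, arXiv:2608.00774.

\bibitem{HJM} S. Hamblen, R. Jones and K. Madhu, \emph{The density of primes in orbits of $z^d+c$}, arXiv:1303.6513.

\bibitem{Ingram} P. Ingram, \emph{Arboreal Galois representations and uniformization of polynomial dynamics}, Bull. Lond. Math. Soc. \textbf{45} (2013), 301--308.

\bibitem{JonesLevy} R. Jones and A. Levy, \emph{Eventually stable rational functions}, arXiv:1603.00673.

\bibitem{Milnor} J. Milnor, \emph{Dynamics in one complex variable}, third edition, Annals of Mathematics Studies 160, Princeton University Press, 2006.

\bibitem{Nekrashevych} V. Nekrashevych, \emph{Self-similar groups}, Mathematical Surveys and Monographs 117, American Mathematical Society, 2005.

\bibitem{Pakovich} F. Pakovich, \emph{Polynomial semiconjugacies, decompositions of iterations, and invariant curves}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017), 1417--1446.

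\bibitem{Pink} R. Pink, \emph{Profinite iterated monodromy groups arising from quadratic polynomials}, preprint, 2013.

\bibitem{Schmidt} H. Schmidt, \emph{Polynomial dynamics and local analysis of small and grand orbits}, arXiv:2009.07609.

\bibitem{Silverman} J. H. Silverman, \emph{The arithmetic of dynamical systems}, Graduate Texts in Mathematics 241, Springer, 2007.

\bibitem{ZieveMueller} M. E. Zieve and P. M\"uller, \emph{On Ritt's polynomial decomposition theorems}, arXiv:0807.3578.

\end{thebibliography}

\end{document}
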